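\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ec}{\mathbf{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title[Gaussian fluctuations of eigenvalues]{Gaussian fluctuations of eigenvalues in heavy-tailed and sparse random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $x_k$ be eigenvalue number $k$ of an $n\times n$ symmetric matrix with independent, identically distributed, symmetric entries of tail index $\alpha\in(0,2)$. We prove that $x_k$ is asymptotically normal on the scale $n^{-1/2}$ whenever $k/n\to a\in(0,1)$ and $a\ne1/2$, and we find the joint limit law of several eigenvalues. We also prove a local law for these matrices on intervals of length $n^{-1+\eps}$. Both results hold for every $\alpha$, on both sides of the mobility edge and at the edge itself. The same method gives a central limit theorem for the eigenvalue counting function of the Erd\H{o}s--R\'enyi graph of fixed mean degree, outside a set of energies whose measure tends to zero.
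\end{abstract}

\maketitle

\section{Introduction and formulation of results}

Let $X$ be a symmetric real random variable with
\[
\Prob[|X|>u]=u^{-\alpha}L(u),\qquad 0<\alpha<2,
\]
where $L$ is slowly varying, and put $b_n=\inf\{u:\Prob[|X|\ge u]\le1/n\}$. A \emph{L\'evy matrix} is a real symmetric $n\times n$ matrix $H$ whose entries on and above the diagonal are independent copies of $X/b_n$. We write $x_1\le\dots\le x_n$ for its eigenvalues, $\psi_1,\dots,\psi_n$ for orthonormal eigenvectors, $\#I$ for the number of eigenvalues in $I$, and $N(E)=\#(-\infty,E]$.

The semicircle law fails for this ensemble. Instead $N(E)/n$ converges to the distribution function $F(E)$ of a symmetric law that depends on $\alpha$, see \cite{BAG,BDG,BCC}. This law has a continuous and strictly positive density $f$; a proof is included below. Cizeau and Bouchaud \cite{CB} predicted a mobility edge, that is, an energy separating extended from localized eigenvectors. Such a transition was established, for certain $\alpha<1$, in \cite{ABL}.

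Our subject is the distribution of a single eigenvalue. Gustavsson \cite{Gu} showed that a bulk eigenvalue of the GUE is asymptotically normal on the scale $\sqrt{\log n}/n$, when the spectrum has width of order one. His theorem has been extended to Wigner matrices with light tails \cite{TV,OR,BM,LS} and to $\beta$-ensembles \cite{BMP}. These extensions rest on precise local laws for the resolvent. For L\'evy matrices, central limit theorems have been proved for smooth linear statistics \cite{BGM}, which do not determine the fluctuations of $x_k$. Set
\[
\gamma_k=\inf\{E:\E N(E)\ge k\}.
\]

\begin{theorem}[The bulk]\label{th1}
Let $H$ be a L\'evy matrix. Suppose that $k/n\to a\in(0,1)$ with $a\neq1/2$, and set $E=F^{-1}(a)$. Then $\sigma^2(E)=\lim n^{-1}\var N(E)$ exists and is positive, and
\[
\frac{\sqrt n\,f(E)}{\sigma(E)}\,(x_k-\gamma_k)\longrightarrow \mathrm N(0,1)
\]
in distribution.
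\end{theorem}

\begin{theorem}[Several eigenvalues]\label{th2}
For a L\'evy matrix the limit
\[
\Lambda(E,E')=\lim_{n\to\infty} n^{-1}\operatorname{Cov}(N(E),N(E'))
\]
exists for all real $E,E'$. If $k_i/n\to F(E_i)$ for $i=1,\dots,m$, then each of the vectors
\[
\big(\sqrt n\,f(E_i)(x_{k_i}-\gamma_{k_i})\big)_{i\le m},\qquad
\big(n^{-1/2}(N(E_i)-\E N(E_i))\big)_{i\le m}
\]
converges in distribution to the centered normal law with covariance matrix $(\Lambda(E_i,E_j))$.
\end{theorem}

\emph{Remark 1.} Away from the median, two eigenvalues whose indices differ by $o(n)$ have limiting correlation one. This is the behavior of sample quantiles in Mosteller's theorem, which is contrasted with the GUE in \cite{Gu}. At the median Theorem \ref{th2} still holds, but we do not claim that the limit is nondegenerate. The case $k/n\to0$ or $1$ is not treated.

\medskip
The proofs require control of the spectrum on intervals shorter than $n^{-1/2}$. We obtain it almost down to the distance between neighboring eigenvalues. Let $G(z)=(H-z)^{-1}$. For fixed $z$ in the upper half plane $\C_+$, the entry $G_{11}(z)$ converges in distribution to a random variable $R(z)$, see \cite{BCC}.

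\begin{theorem}[Short intervals]\label{th3}
Let $H$ be a L\'evy matrix. The law of $R(z)$ extends continuously to $\C_+\cup\R$. Let $E\in\R$ and $\eps>0$.

\emph{(a)} If $z_n\to E$ and $\im z_n\ge n^{-1+\eps}$, then $G_{11}(z_n)\to R(E)$ in distribution.

\emph{(b)} If both endpoints of the interval $I_n$ tend to $E$ and $|I_n|\ge n^{-1+\eps}$, then
\[
\frac{\#I_n}{n|I_n|}\longrightarrow f(E),\qquad
\frac1{|I_n|}\sum_{x_j\in I_n}\psi_j(1)^2\longrightarrow\frac1\pi\im R(E),
\]
in probability and in distribution respectively.
\end{theorem}

\emph{Remark 2.} Bordenave and Guionnet \cite{BG} proved a local law for stable entries, away from an exceptional set of energies, on scales no shorter than $n^{-1/2}$. Shorter scales were reached in \cite{ALY,ALM} in parts of the delocalized phase, by comparison with a Gaussian perturbation. Those papers give rates of convergence, which we do not. The results of \cite{ABL} let $|I|\to0$ after $n\to\infty$. By Theorem \ref{th3}, the order parameter $\im R(E)$ is already seen by $n^\eps$ consecutive eigenvectors, and its law has no jump at a mobility edge.

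\medskip
The method also applies to sparse graphs. Here the limiting spectrum has a dense set of atoms, and we obtain a statement for most energies only. Let $\Phi$ be the standard normal distribution function.

\begin{theorem}[Sparse graphs]\label{th4}
Fix $d>0$ and let $H$ be the adjacency matrix of the Erd\H{o}s--R\'enyi graph $\mathcal G(n,d/n)$. There is a function $\sigma$, defined and positive almost everywhere, such that for every $M$
\[
\int_{-M}^M\sup_t\Big|\Prob\big[N(E)-\E N(E)\le t\sigma(E)\sqrt n\,\big]-\Phi(t)\Big|\,dE\longrightarrow0 .
\]
\end{theorem}

\emph{Remark 3.} For fixed $d$, central limit theorems are known for smooth statistics \cite{ST,BGM} and for the rank \cite{GKSS}. Individual eigenvalues were treated in \cite{He} when $d$ grows like a power of $n$.

\medskip
\emph{Remark 4.} All four theorems come from Lemma \ref{key}, which says that a diagonal resolvent entry nearly stops moving as $z$ approaches the real axis. Its proof does not distinguish localized from extended states. Two of its ingredients come from work on trees at weak disorder: hyperbolic contraction of the resolvent recursion \cite{FHS}, and the use of the defect in Jensen's inequality \cite{ASW}. We combine them with a mass transport identity, in the spirit of \cite{AL}, which removes the need for a small parameter.

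\section{Proofs of Theorems \ref{th1}, \ref{th2} and \ref{th4}}

Unless stated otherwise, $H$ is either of the two ensembles and $z=E+i\eta\in\C_+$. A prime on a function of $z$ denotes its derivative. Let $\Pi$ be the measure on $(0,\infty)$ with $\Pi(\xi,\infty)=\xi^{-\alpha/2}$. We shall use two known results, both for fixed $z$.

\begin{theorem}\label{known}
\emph{(a) (Bordenave--Caputo--Chafa\"i \cite{BCC})} For a L\'evy matrix, $G_{11}(z)$ converges in distribution to a variable $R(z)$ that has the same law as
\[
-\Big(z+\sum_j\xi_j^*R_j(z)\Big)^{-1}.
\]
Here $\{\xi_j^*\}$ is a Poisson process of intensity $\Pi$, and the $R_j$ are copies of $R$, independent of each other and of the process.

\emph{(b) (Benaych-Georges--Guionnet--Male \cite{BGM}; see also \cite{ST})} In both ensembles the finite-dimensional distributions of $n^{-1/2}(\tr G(z)-\E\tr G(z))$, $z\in\C\setminus\R$, converge to those of a centered Gaussian process.
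\end{theorem}

Let $\tilde H$ be $H$ without its last row and column, and let $\tilde G$ be its resolvent. For $j<n$ put $a_j=H_{jn}$, $\xi_j=a_j^2$ and $g_j=\tilde G_{jj}$. The Schur complement formula reads
\begin{equation}\label{schur}
G_{nn}=-1/\zeta,\qquad \zeta=z-H_{nn}+a^T\tilde Ga .
\end{equation}
For real vectors $b$ we have $\im b^TGb=\eta|Gb|^2$. Hence
\begin{equation}\label{ward}
\eta|G_{jj}'|\le\eta\sum_l|G_{jl}|^2=\im G_{jj},\qquad
\sum_{j<n}|G_{jj}-g_j|=\sum_{j<n}\frac{|G_{jn}|^2}{|G_{nn}|}\le\frac1\eta .
\end{equation}
Define the smoothed counting function $N(z)=-\pi^{-1}\sum_j\arg(x_j-z)$, with arguments in $(-\pi,0)$. Define $\tilde N(z)$ from $\tilde H$ in the same way. Since $G_{nn}=\det(\tilde H-z)/\det(H-z)$,
\begin{equation}\label{arg}
N(z)-\tilde N(z)=\frac1\pi\arg G_{nn}(z)\in(0,1),\qquad
\partial_\eta N(z)=\frac1\pi\re\tr G(z).
\end{equation}

The vectors $(H_{ij})_{j\le i}$, $1\le i\le n$, are independent. Let $S$ be a function of $H$ that is invariant under relabelling of the indices, and let $\tilde S$ be any function of $\tilde H$. The Efron--Stein inequality gives
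\begin{equation}\label{ES}
\var S\le n\,\E|S-\tilde S|^2 .
\end{equation}
By (\ref{ward}) and (\ref{ES}), for a L\'evy matrix and fixed $z$, the empirical distributions of the $G_{jj}(z)$ and of the $g_j(z)$ converge in probability to the law of $R(z)$. If $|S-\tilde S|\le1$, then Azuma's inequality bounds every moment of $n^{-1/2}(S-\E S)$. This applies to $N(z)$ and, by interlacing, to $N(E)$.

For the graph, let $\mathcal E_n(K)$ be the set of $E\in[-K,K]$ such that
\[
\E\big[\im G_{nn}(E+i\eta)+|G_{nn}(E+i\eta)|^{1/2}\big]\le K\qquad\text{for all }0<\eta\le1 .
\]
We call a sequence $E_n\to E$ \emph{admissible} in either of two cases. In the first, $H$ is a L\'evy matrix and the sequence is arbitrary. In the second, $H$ is the adjacency matrix, $E_n=E$, and $n$ runs through integers with $E\in\mathcal E_n(K)$ for a fixed $K$.

The next three lemmas are proved in Section \ref{short}, Section \ref{variance} and Appendix \ref{appB}.

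\begin{lemma}\label{mean}
For a L\'evy matrix, $E_n\to E$ and fixed $t<t'$,
\[
\E N(E_n+t'/\sqrt n)-\E N(E_n+t/\sqrt n)=(t'-t)f(E)\sqrt n+o(\sqrt n).
\]
\end{lemma}

\begin{lemma}\label{approx}
For an admissible sequence,
\[
\lim_{\eta\to0}\limsup_{n\to\infty}\frac1n\var\big(N(E_n)-N(E+i\eta)\big)=0 .
\]
\end{lemma}

\begin{lemma}\label{positive}
For an admissible sequence with $E\ne0$, we have $\liminf n^{-1}\var N(E_n)>0$.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
Write $S^\circ=n^{-1/2}(S-\E S)$. By (\ref{arg}),
\[
N^\circ(E+i\eta)=N^\circ(E+iT)-\frac1\pi\int_\eta^T\re\,(\tr G(E+iy))^\circ\,dy .
\]
At $z=E+iT$ we have $|\zeta-z|\le|H_{nn}|+T^{-1}\sum\xi_j$, and $\sum\xi_j$ is tight. Apply (\ref{ES}) with $\tilde S=\tilde N+1/2$. It shows that $N^\circ(E+iT)\to0$ in $L^2$ as $T\to\infty$, uniformly in $n$.

By (\ref{ward}), Cauchy's estimate and (\ref{ES}), $\var\tr G'(z)\le Cn$ on compact subsets of $\C_+$. So the integral is approximated in $L^2$ by Riemann sums, uniformly in $n$. Theorem \ref{known}(b) now shows that the variables $N^\circ(z)$, $z\in\C_+$, have a jointly Gaussian limit. Their covariances converge because their moments are bounded.

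Let $E_{i,n}\to E_i$ be admissible sequences. By Lemma \ref{approx}, the limiting covariance of $N^\circ(E_i+i\eta)$ and $N^\circ(E_j+i\eta)$ converges as $\eta\to0$. Call the limit $\Lambda(E_i,E_j)$. The same lemma gives
\begin{equation}\label{clt}
\big(N^\circ(E_{i,n})\big)_{i\le m}\longrightarrow \mathrm N\big(0,(\Lambda(E_i,E_j))\big),
\end{equation}
together with convergence of the covariances. Up to here the argument applies to both ensembles.

Now let $H$ be a L\'evy matrix. Since $F$ is strictly increasing, $\gamma_{k_i}\to E_i$. For every $\delta>0$ we have $\E N(\gamma_k-\delta/\sqrt n)\le k\le\E N(\gamma_k+\delta/\sqrt n)$. Therefore Lemma \ref{mean}, with $E_{i,n}=\gamma_{k_i}+t_i/(f(E_i)\sqrt n)$, gives
\[
\E N(E_{i,n})=k_i+t_i\sqrt n+o(\sqrt n).
\]
Consequently
\[
\Prob[x_{k_i}\le E_{i,n}\text{ for all }i]=\Prob[N^\circ(E_{i,n})\ge-t_i+o(1)\text{ for all }i].
\]
Theorem \ref{th2} follows from (\ref{clt}), and Theorem \ref{th1} then follows from Lemma \ref{positive}.
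\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
The function $\E[\im G_{nn}+\sqrt2\re(-iG_{nn})^{1/2}]$ is positive and harmonic in $\C_+$, and it is at most $3$ at $z=i$. It dominates the expectation that defines $\mathcal E_n(K)$. By the Herglotz representation and the Hardy--Littlewood maximal inequality, $[-M,M]\setminus\mathcal E_n(K)$ has measure at most $C_M/K$ when $K\ge M$. By Fatou's lemma, almost every $E$ belongs, for some $K$, to infinitely many of the sets $\mathcal E_n(K)$.

For such an $E\ne0$ the previous proof shows that
\[
\sigma^2(E)=\lim_{\eta\to0}\lim_{n\to\infty}n^{-1}\var N(E+i\eta)
\]
exists, and it is positive by Lemma \ref{positive}. By (\ref{clt}), the integrand in the theorem, multiplied by $\one\{E\in\mathcal E_n(K)\}$, tends to zero for almost every $E$. The upper limit of the integral is thus at most $C_M/K$, and $K$ is arbitrary.
\end{proof}

\section{The derivative of a resolvent entry}

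For a L\'evy matrix fix $0<p<\alpha/2<q<s<1$. For the graph take $p=q=1/4$ and $s=1/2$. In both cases
\begin{equation}\label{potter}
n\,\E\min(1,\lambda\xi_1)\le C(\lambda^p+\lambda^q),\qquad\lambda>0 .
\end{equation}
This is clear for the graph. For a L\'evy matrix it follows by integrating the inequality $n\Prob[\xi_1>u]\le C(u^{-p}+u^{-q})$. That inequality is Potter's bound when $ub_n^2$ is large, and otherwise it follows from $n\le Cb_n^{2q}$.

\begin{lemma}\label{key}
Let $0<\eps<1$, $K\ge1$, $|E|\le K$ and $n^{-1+\eps}\le\eta\le1$. Let $\chi$ and $\tilde\chi$ be functions of $H$ and of $\tilde H$ respectively, with values in $[0,1]$ and invariant under relabelling. Suppose that
\begin{equation}\label{W}
|\chi-\tilde\chi|\le Kn^{-\eps},\qquad \E\big[\chi\,(\im G_{nn}+|G_{nn}|^s)\big]\le K .
\end{equation}
Then
\[
\E\big[\chi\,|G_{nn}'/G_{nn}|\big]\le C\eta^{c-1},
\]
where $C,c>0$ depend only on $\eps$, $K$ and the ensemble.
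\end{lemma}

The trivial bound is $1/\eta$; the point is that $\eta^{c-1}$ is integrable. The idea is as follows. By (\ref{schur}), the quotient $\eta G_{nn}'/\im G_{nn}$ is nearly a weighted mean of the same quotients at the other indices, rotated by the angle $2\arg G_{nn}$. Exchangeability prevents the averaging from reducing a suitably weighted second moment, so the quotients must be nearly equal. Their common value is then nearly invariant under the rotation, and so it is small.

\begin{proof}
We may assume that $n$ is large.

\emph{Step 1: Preliminary estimates.} Write $\Ec Z=\E[\chi Z]$ and $\langle c_j\rangle=n^{-1}\sum_{j<n}c_j$. Since $n^{-\eps}\le\eta^\eps$, replacing $\chi$ by $\tilde\chi$ changes the expectation of a bounded variable by $O(\eta^\eps)$. We use $\chi$ when we permute indices and $\tilde\chi$ when we condition on $\tilde H$.

With constants $C,c>0$ as in the statement, call a random variable $Z$
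\begin{align*}
\text{\emph{small} if }\quad&\Ec\min(1,|Z|)\le C\eta^c,\\
\text{\emph{tame} if }\quad&\Ec\one\{|Z|>M\}\le C(M^{-c}+\eta^c)\quad\text{for all }M\ge1 .
\end{align*}
Both classes are closed under sums, products and positive powers. A tame variable times a small one is small, as one sees by taking $M$ to be a small power of $1/\eta$. It follows that if $1/Z$ is tame and $Z-Z_1$ is small, then $1/Z_1$ is tame.

By (\ref{W}) and (\ref{ward}), the variables $1/\zeta$, $g_1$ and $A=\langle\im g_j+|g_j|^s\rangle$ are tame. Let $c_j\in[0,2]$ be functions of $\tilde H$. By (\ref{potter}) and H\"older's inequality,
\[
\E\Big[\min\Big(1,\lambda\sum_j\xi_j|g_j|c_j\Big)\Big|\tilde H\Big]\le C(\lambda^p+\lambda^q)(1+A)\langle c_j\rangle^{c}.
\]
Taking $\lambda=1/M$ and $\lambda=1$, we obtain
\begin{equation}\label{sums}
\sum_j\xi_j|g_j|\text{ is tame},\qquad \sum_j\xi_j|g_j|c_j\text{ is small if }\langle c_j\rangle\text{ is small}.
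\end{equation}
By (\ref{potter}), $\sum\xi_j$ is also tame, while $\xi_1$ and $H_{nn}$ are small.

Put $v_j=\eta g_j'$ and
\[
\hat\zeta=z+\sum_j\xi_jg_j,\qquad \hat v=\eta+\sum_j\xi_jv_j .
\]
We claim that $\zeta-\hat\zeta$ and $\eta\zeta'-\hat v$ are small. Apart from $H_{nn}$, they have the form $\sum_{i\ne j}a_ia_jB_{ij}$ with $B=\tilde G$ or $B=\eta\tilde G^2$. In both cases
\[
n^{-2}\sum_{i,j}|B_{ij}|^2\le\frac{A}{n\eta}\le An^{-\eps}.
\]
For the graph, the conditional mean of the modulus of this sum is at most $d^2(An^{-\eps})^{1/2}$. For a L\'evy matrix, replace $a_j$ by $a_j\one\{\xi_j\le M\}$. This changes nothing outside an event of probability $CM^{-p}$. By symmetry the conditional second moment is then at most $CM^2An^{-\eps}$. The choice $M=n^{\eps/4}$ proves the claim. In particular $\zeta$, $\hat\zeta$ and $1/\hat\zeta$ are tame.

Consider the following points of the convex cone $\mathcal K=\{(g,v)\in\C_+\times\C:|v|\le\im g\}$:
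\[
P_j=(G_{jj},\eta G_{jj}'),\qquad Q_j=(g_j,v_j),\qquad \hat P=(-1/\hat\zeta,\ \hat v/\hat\zeta^2).
\]
Let $\hat\zeta_j,\hat v_j,\hat P_j$ be defined with the $j$th term left out of the sums. By the claim, by (\ref{ward}) and by Cauchy's estimate on a circle of radius $\eta/2$,
\begin{equation}\label{close}
P_n-\hat P,\qquad P_n-\hat P_1,\qquad P_1-Q_1\qquad\text{are small}.
\end{equation}
By exchangeability $1/G_{11}$ is tame, and hence so is $1/g_1$.

\emph{Step 2: An antisymmetric function.} For $\xi\ge0$ and $P=(g,v)$, $Q=(h,w)$ in $\mathcal K$, let
\[
J_\xi(P,Q)=\frac{\xi\im g\im h}{|1-\xi gh|^2}\Big(\frac{|v|^2}{(\im g)^2}-\frac{|w|^2}{(\im h)^2}\Big).
\]
Let $\omega$ be the continuous function equal to $1$ on $[0,1]$, to $0$ on $[2,\infty)$, and linear in between. For $0<\delta\le1$ set
\[
J_\xi^\delta(P,Q)=J_\xi(P,Q)\,\omega(\delta|g|)\,\omega(\delta|h|)\,\omega\big(\delta/|1-\xi gh|\big)\one\{\xi\le1/\delta\}.
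\]
The function $|v|^2/\im g$ is Lipschitz on $\mathcal K$. Hence the supremum and the Lipschitz constant of $J^\delta_\xi$ are at most $C\xi\delta^{-C}$. By (\ref{potter}),\[
\mathcal J(P,Q)=(n-1)\,\E J^\delta_{\xi_1}(P,Q)
\]
has supremum and Lipschitz constant at most $C\delta^{-C}$. It is antisymmetric, so $\Ec\mathcal J(P_1,P_n)=0$. As $\xi_1$ is independent of $(\tilde\chi,Q_1,\hat P_1)$, (\ref{close}) gives
\[
\E\Big[\tilde\chi\sum_{j<n}J^\delta_{\xi_j}(Q_j,\hat P_j)\Big]=\E[\tilde\chi\,\mathcal J(Q_1,\hat P_1)]=O(\delta^{-C}\eta^c).
\]
Fix $\delta$ to be a positive power of $\eta$ with an exponent so small that the right side is $O(\eta^{c/2})$.

For $1\le j<n$ put $y_j=\xi_j\im g_j$ and $u_j=v_j/\im g_j$. Put also $y_0=\eta$ and $u_0=1$. For $j\ge0$ let
\[
Y=\sum_{l\ge0}y_l=\im\hat\zeta,\qquad
T_j=\frac{y_j(Y-y_j)}{|\hat\zeta|^2},\qquad
U_j=\frac{\sum_{l\ge0,\,l\ne j}y_lu_l}{Y-y_j},
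\]
with $0/0=0$. Then $|u_j|,|U_j|\le1$ and $\sum_jT_j\le1$. Since $1+\xi_jg_j/\hat\zeta_j=\hat\zeta/\hat\zeta_j$, we have
\[
J_{\xi_j}(Q_j,\hat P_j)=T_j(|u_j|^2-|U_j|^2),\qquad j\ge1 .
\]
The error made by removing the cutoffs is at most the sum of $T_j$ over the indices where some cutoff differs from $1$. There are three cases.
\begin{itemize}
\item Indices with $|g_j|>1/\delta$ contribute at most $|\hat\zeta|^{-1}\sum\xi_j|g_j|\one\{|g_j|>1/\delta\}$. This is small by (\ref{sums}), since the proportion of such indices is at most $A\delta^s$.
\item Indices with $|\hat\zeta_j|<\delta$ have $Y-y_j<\delta$. They contribute at most $\delta/|\hat\zeta|$.
\item If $|\hat\zeta/\hat\zeta_j|<\delta$ or $\xi_j>1/\delta$ for some $j$, then one of the tame variables $(|z|+\sum\xi_l|g_l|)/|\hat\zeta|$ and $\sum\xi_l$ exceeds $1/\delta$.
\end{itemize}
The error is therefore small, and it is bounded by $1$. Also $T_0\le\min(1,\eta/|\hat\zeta|)$ is small. We conclude that
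\begin{equation}\label{D}
\Ec D=O(\eta^c),\qquad D=\sum_{j\ge0}T_j(|u_j|^2-|U_j|^2).
\end{equation}

\emph{Step 3: The quotients are nearly equal.} Note that
\[
\sum_jy_j(Y-y_j)|u_j|^2=\sum_jy_j\sum_{l\ne j}y_l|u_l|^2 .
\]
By the usual formula for a variance,
\[
|\hat\zeta|^2D=\sum_{j\ge0}\frac{y_j}{2(Y-y_j)}\sum_{l,m\ne j}y_ly_m|u_l-u_m|^2 .
\]
Thus $D\ge0$, and $D$ is small by (\ref{D}). Since $Y\le|\hat\zeta|$ and $\hat\zeta$ is tame, the sum
\[
\sum y_jy_ly_m|u_l-u_m|^2\le2|\hat\zeta|^3D,
\]
taken over distinct $j,l,m\ge1$, is small.

With probability bounded away from zero, at least three of the $\xi_j$ are $\ge1$. Given this event, a randomly chosen ordered triple of such indices is uniformly distributed and independent of $\tilde H$. Therefore $\im g_1\im g_2\im g_3\,|u_1-u_2|^2$ is small.

For $P=(g,v)$ and $Q=(h,w)$ write $[P,Q]=v\im h-w\im g$. Multiplying by the tame variable $\im g_1\im g_2\im g_3$ and taking the square root, we find that $[Q_1,Q_2]\im g_3$ is small. With $\kappa=\langle\min(1,\im g_j)\rangle$, averaging over the third index gives
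\[
\Ec\big[\kappa\min(1,|[Q_1,Q_2]|)\big]\le C\eta^c .
\]
So $[Q_1,Q_2]\one\{\kappa\ge\eta^{c/2}\}$ is small. On the other hand $\im g_1\one\{\kappa<\eta^{c/2}\}$ is small by exchangeability, and $|[Q_1,Q_2]|\le2\im g_1\im g_2$. Hence
\begin{equation}\label{bracket}
[Q_1,Q_2]\quad\text{is small}.
\end{equation}

\emph{Step 4: The rotation.} We use (\ref{bracket}) twice. First, by (\ref{close}) and exchangeability, the variables $[P_1,P_2]$, $[P_n,P_1]$ and $[\hat P,Q_1]$ are in turn small. Therefore
\begin{equation}\label{rot1}
\hat\zeta^2[\hat P,Q_1]=\hat v\im g_1-v_1Y\,\hat\zeta^2/|\hat\zeta|^2\quad\text{is small}.
\end{equation}
Second, let $c_j=|[Q_j,Q_1]|/|g_jg_1|\in[0,2]$. Then $c_2$ is small, and hence so is $\langle c_j\rangle$. By (\ref{sums}),
\begin{equation}\label{rot2}
\hat v\im g_1-v_1Y=\eta(\im g_1-v_1)+\sum_j\xi_j[Q_j,Q_1]\quad\text{is small}.
\end{equation}
The difference between (\ref{rot1}) and (\ref{rot2}) has modulus $2|v_1|Y^2/|\hat\zeta|$. By (\ref{close}), $\eta|G_{11}'|(\im G_{nn})^2$ is small.

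Put $\rho_j=\min(1,\eta|G_{jj}'|)$, so that $\rho_j\le\im G_{jj}$. By the Cauchy--Schwarz inequality and exchangeability,
\[
\Ec\Big(\frac1n\sum_{j\le n}\rho_j\Big)^3\le\Ec[\rho_1\rho_n^2]+\frac1n\le C\eta^c .
\]
Thus $\eta G_{nn}'$ is small. So is $\eta G_{nn}'/G_{nn}$, whose modulus is at most $1$. This proves the lemma.
\end{proof}

\section{The number of eigenvalues in a short interval}\label{short}

In this section $H$ is a L\'evy matrix. We first show that (\ref{W}) holds as long as many resolvent entries have moderate size. Lemma \ref{key} will then show that they keep this size as $\eta$ decreases.

\begin{lemma}\label{decay}
Fix $K\ge1$ and $0<\eps<1$. Let $\eta\ge n^{-1+\eps}$ and let $n$ be large. On the event that $1/K\le|g_j|\le K$ for at least $n/3$ indices,
\[
\big|\E[e^{it\zeta}|\tilde H]\big|\le\frac{C}{(1+t)^{2}}\quad(t\ge0),\qquad
\E\big[\im G_{nn}+|G_{nn}|^s\,\big|\tilde H\big]\le C .
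\]
\end{lemma}

\begin{proof}
We have $-1/(\zeta+i\delta)=i\int_0^\infty e^{it\zeta-t\delta}dt$. So the first bound implies that $\im(-1/(\zeta+i\delta))$ has conditional mean at most $C$ for all $\delta\ge0$. This gives $\Prob[|\zeta|\le\delta\,|\tilde H]\le4C\delta$, and the second bound follows.

For $t\ge n$ the first bound follows from $|e^{it\zeta}|\le e^{-t\eta}\le\exp(-t^\eps)$. Let $2\le t\le n$, fix $\tilde H$ and put $\tau=(Kt)^{-1/2}$. Since $\alpha<2$, we have $\tau b_n\to\infty$ uniformly in $t$. Call $j$ \emph{active} if $\tau/2<|a_j|\le\tau$. By regular variation this has probability at least $ct^p/n$. Given that $j$ is active, $\sigma=a_j/\tau$ is symmetric, and its law converges, uniformly in $t$, to a law without atoms.

Let $\varphi(\sigma)=\exp(i\theta\sigma^2+i\ell\sigma)$, where $\theta,\ell\in\C$ and $K^{-2}\le|\theta|\le1$. Put $\|\varphi\|=\max_{[-1,1]}|\varphi|$. We claim that there is a constant $\rho\in(0,1)$ with
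\begin{equation}\label{spin}
|\E\varphi(\sigma)|\le\rho\|\varphi\|
\end{equation}
for all large $n$. If not, then along some sequence $\varphi(\sigma)/\|\varphi\|$ converges in probability to a constant of modulus one. The same is true of $\varphi(-\sigma)/\|\varphi\|$. Since $\varphi(\sigma)\varphi(-\sigma)=e^{2i\theta\sigma^2}$, we get $e^{2i\theta(\sigma^2-\sigma_*^2)}\to1$ in probability for an independent copy $\sigma_*$. But the exponent has modulus at most $2$, and it stays away from zero with probability bounded below. This proves (\ref{spin}).

Let $m=\lceil2\log t/\log(1/\rho)\rceil$, so that $m=O(\log n)$. Divide the indices with $1/K\le|g_j|\le K$ into $m$ groups, each of size at least $n/(4m)$. For each such index $i$, (\ref{ward}) shows that at most $Kn^{1-\eps/2}$ indices $j$ have $|\tilde G_{ij}|>n^{-\eps/4}$. Go through the groups in order. From each choose the first active index $j$ such that $|\tilde G_{ij}|\le n^{-\eps/4}$ for all previously chosen $i$. In every group at least $n/(8m)$ indices satisfy the last condition. So the procedure fails with probability at most $m\exp(-ct^p/m)\le Ct^{-2}$.

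Suppose that it succeeds, and let $\mathcal T$ be the chosen set. Condition on the set of active indices, on $H_{nn}$ and on the $a_j$ with $j\notin\mathcal T$. The variables $\sigma_j=a_j/\tau$, $j\in\mathcal T$, are then independent copies of $\sigma$, and
\[
e^{it\zeta}=b\,e^{iW}\prod_{j\in\mathcal T}\varphi_j(\sigma_j),\qquad
W=K^{-1}\sum_{i\ne j\in\mathcal T}\tilde G_{ij}\sigma_i\sigma_j .
\]
Here $b$ is constant and each $\varphi_j$ satisfies (\ref{spin}). The moduli of the coefficients of $W$ have sum at most $m^2n^{-\eps/4}\le1$. Since $|e^{it\zeta}|\le1$ for all real values of the $\sigma_j$, we have $|b|\prod\|\varphi_j\|\le e$.

Expand $e^{iW}$ in a power series. A monomial of $W^r$ involves at most $2r$ variables, and (\ref{spin}) applies to all the others. The conditional expectation therefore has modulus at most $e\sum_r\rho^{m-2r}/r!\le Ct^{-2}$.
\end{proof}

Fix $K_0$, and consider $z$ with $|E|\le K_0$ and $n^{-1+\eps}\le\eta\le1$. By Lemma \ref{limit}(a) in the appendix, there is a constant $B$ such that $\Prob[|\log|R(z)||<B]\ge0.95$ for all these $z$. Let $\phi:\C\to[0,1]$ be Lipschitz, with $\phi(g)=1$ if $|\log|g||\le B+2$ and $\phi(g)=0$ if $|\log|g||\ge B+3$. Let $\Theta:[0,1]\to[0,1]$ be Lipschitz, equal to $0$ on $[0,1/2]$ and to $1$ on $[2/3,1]$. Put
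\[
\chi(z)=\Theta\Big(\frac1n\sum_{j\le n}\phi(G_{jj})\Big),\qquad
\tilde\chi(z)=\Theta\Big(\frac1n\sum_{j<n}\phi(g_j)\Big).
\]
By (\ref{ward}), the two averages differ by $O(n^{-\eps})$. So, for large $n$, both $\chi$ and $\tilde\chi$ vanish outside the event $\tilde\Omega=\{\sum\phi(g_j)\ge n/3\}$. This event depends only on $\tilde H$, and Lemma \ref{decay} applies on it. Hence (\ref{W}) holds with a constant independent of $z$ and $n$.

\begin{lemma}\label{descent}
There are $C,c>0$ with the following property. Let $E_n\to E$, $|E|<K_0$ and $0<\eta_0\le1$. Then, with probability at least $1-C\eta_0^c-o(1)$, we have for all $\eta\in[n^{-1+\eps},\eta_0]$
\[
\chi(E_n+i\eta)=1,\qquad|\log G_{nn}(E_n+i\eta)-\log G_{nn}(E+i\eta_0)|\le2\eta_0^c .
\]
\end{lemma}

\begin{proof}
Let
\[
L_j=\int_{n^{-1+\eps}}^{\eta_0}\big(\chi\,|G_{jj}'/G_{jj}|\big)(E_n+i\eta)\,d\eta .
\]
Lemma \ref{key} gives $\E L_j\le C\eta_0^{2c}$ for some $c>0$. With the stated probability the following three things therefore hold: $L_n\le\eta_0^c$; at most $0.1n$ of the $L_j$ exceed $1$; and at least $0.9n$ indices have $|\log|G_{jj}(E+i\eta_0)||<B$. By (\ref{ward}), moving from $E+i\eta_0$ to $E_n+i\eta_0$ changes every $\log G_{jj}$ by at most $|E_n-E|/\eta_0=o(1)$. In particular $\chi(E_n+i\eta_0)=1$.

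Suppose that $\chi=1$ on the segment from $E_n+i\eta_0$ to $E_n+i\eta$. Then at least $0.8n$ indices have $\phi(G_{jj}(E_n+i\eta))=1$. As $0.8>2/3$, we have $\chi=1$ in a neighborhood of this point. By continuity $\chi=1$ on the whole range of $\eta$. The second assertion now follows from the bound on $L_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $n\to\infty$ in Lemma \ref{descent} with $\eta$ fixed. The laws of $\log R(E+i\eta)$ and $\log R(E+i\eta_0)$ are then at bounded Lipschitz distance $O(\eta_0^c)$, uniformly in $\eta\le\eta_0$ and $|E|<K_0$. Since the law is continuous in $\C_+$, it extends continuously to $\R$. A second application of Lemma \ref{descent} gives (a).

The Stieltjes transform of $F$ is $\E R(z)$. By Lemma \ref{limit}(b) its imaginary part extends continuously to $\R$. So $F$ has the continuous positive density
\[
f(E)=\frac1\pi\re\int_0^\infty\E e^{-it/R(E)}dt .
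\]

For (b), let $z_n$ be as in (a). We first show that for each $t\ge0$
\begin{equation}\label{cond}
\E[e^{it\zeta(z_n)}|\tilde H]\longrightarrow\E e^{-it/R(E)}\qquad\text{in probability}.
\end{equation}
At a fixed point $z_0=E+i\eta_0$, the off-diagonal estimate in Step 1 shows that $\zeta-\hat\zeta\to0$ in probability. By regular variation,
\[
n(1-\E e^{i\xi_1w})\to\int(1-e^{i\xi w})\,\Pi(d\xi)
\]
locally uniformly in $\im w\ge0$. The $g_j(z_0)$ are bounded, and their empirical distribution converges to the law of $R(z_0)$. Hence $\E[e^{it\zeta(z_0)}|\tilde H]\to\E e^{-it/R(z_0)}$ in probability, by Theorem \ref{known}(a). By Lemma \ref{descent} and tightness, $\zeta(z_n)-\zeta(z_0)\to0$ in probability if first $n\to\infty$ and then $\eta_0\to0$. This proves (\ref{cond}).

From now on everything is evaluated at $z_n$. Let $\Psi=\E[\im G_{nn}|\tilde H]$ and $c_0=\pi f(E)$. By Lemma \ref{decay} we may integrate (\ref{cond}) over $t$ on $\tilde\Omega$. This gives $\one_{\tilde\Omega}(\Psi-c_0)\to0$ in $L^1$.

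Put $V=n^{-1}\im\tr G$, $\tilde V=n^{-1}\im\tr\tilde G$ and $h(x)=\max(-1,\min(1,x-c_0))$. By (\ref{ward}),
\[
|\chi h(V)-\tilde\chi h(\tilde V)|\le Cn^{-\eps}\one_{\tilde\Omega}.
\]
We decouple the last index from the trace, much as in the proof of Minami's estimate in \cite{CGK}. By exchangeability and Lemma \ref{decay},
\begin{align*}
\E[\chi h(V)(V-c_0)]&=\E[\chi h(V)(\im G_{nn}-c_0)]\\
&=\E[\tilde\chi h(\tilde V)(\Psi-c_0)]+O(n^{-\eps})\longrightarrow0 .
\end{align*}
Here $h(V)(V-c_0)=\min(|V-c_0|,|V-c_0|^2)$, and $\chi\to1$ in probability by Lemma \ref{descent}. Thus $V\to\pi f(E)$ in probability.

Let $e_n$ be the midpoint of $I_n$. Apply this, with $\eps/2$ in place of $\eps$, to $z_n=e_n+|I_n|w$ for $w\in\C_+$. It says that the Poisson integral of the measure
\[
\frac1{n|I_n|}\sum_j\delta_{(x_j-e_n)/|I_n|}
\]
tends to $f(E)$ at every $w$. The measure therefore converges vaguely, in probability, to $f(E)$ times Lebesgue measure. This is the first statement in (b).

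For the second, replace the weights $1/n$ by $\psi_j(1)^2$. The Poisson integral becomes $\pi^{-1}\im G_{11}(e_n+|I_n|w)$. By Lemma \ref{descent}, the difference of its values at any two points $w$ tends to zero in probability. By (a), it converges in distribution to the random constant $\pi^{-1}\im R(E)$, and we conclude in the same way.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mean}]
By Theorem \ref{th3}, the number of eigenvalues in the interval, divided by $\sqrt n$, tends to $(t'-t)f(E)$ in probability. Its variance is bounded by (\ref{ES}), so its mean has the same limit.
\end{proof}

\section{The variance of the number of eigenvalues}\label{variance}

\begin{proof}[Proof of Lemma \ref{approx}]
Take $\eps=1/3$ and $\eta_*=n^{-2/3}$. For the graph put $\chi=\tilde\chi=1$. Then (\ref{W}) holds by admissibility, and integrating Lemma \ref{key} over $\eta$ gives the conclusion of Lemma \ref{descent}. So that conclusion is available in both ensembles.

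By (\ref{arg}) and (\ref{ES}),
\begin{multline}\label{v1}
\frac1n\var\big(N(E_n+i\eta_*)-N(E+i\eta_0)\big)\\
\le\E|\arg G_{nn}(E_n+i\eta_*)-\arg G_{nn}(E+i\eta_0)|^2\le C\eta_0^c+o(1).
\end{multline}

It remains to treat $\Delta=N(E_n)-N(E_n+i\eta_*)$. We have
\[
|\Delta|\le\sum_j\min\Big(1,\frac{\eta_*}{|x_j-E_n|}\Big)
\le4\eta_*\sum_{l\ge0}\im\tr G(E_n+i2^l\eta_*).
\]
The terms with $2^l\eta_*>\eta_0$ contribute at most $8n\eta_*/\eta_0$. On the event of Lemma \ref{descent}, each of the other terms can be multiplied by $\chi$. By (\ref{W}), their contribution on that event has expectation $O(n^{1/3}\log n)$. As $\eta_0$ is arbitrary, $n^{-1/2}\Delta\to0$ in probability. Its centered fourth moment is bounded, so $\var\Delta=o(n)$. Together with (\ref{v1}) this proves the lemma.
\end{proof}

\appendix

\section{The limiting resolvent}

The real form of the fixed point equation used here goes back to \cite{CB}; see also \cite{ABL}. For a random variable $W$ in the closed upper half plane, let $W^\flat=\re W+\mathcal C\im W$, where $\mathcal C$ is an independent standard Cauchy variable. Given $W$, the law of $W^\flat$ is harmonic measure seen from $W$. Put $\beta=\alpha/2$, and let $S_1,S_2$ be independent copies of the positive stable variable $\sum_j\xi_j^*$.

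\begin{lemma}\label{limit}
\emph{(a)} The variables $\log|R(z)|$, with $|\re z|\le K_0$ and $0<\im z\le1$, form a tight family.

\emph{(b)} Suppose that $z_l\in\C_+$ tends to $E\in\R$ and that $R(z_l)\to R$ in distribution. Then the numbers $A_\pm=\E(R^\flat)_\pm^\beta$ are finite and positive, and $-1/R^\flat$ has the law of
\begin{equation}\label{Z}
Z=E+A_+^{1/\beta}S_1-A_-^{1/\beta}S_2 .
\end{equation}
Moreover $\E\im R(z_l)\to\re\int_0^\infty\E e^{-it/R}dt>0$.
\end{lemma}

\begin{proof}
Define $A_\pm(z)$ from $R(z)$ in the same way, and let $A=A_+(z)+A_-(z)$. This is finite because $R(z)$ is bounded. Harmonic measure is invariant under $w\mapsto-1/w$, and sums of independent Cauchy variables are Cauchy. By Theorem \ref{known}(a) and the scaling property of $\Pi$, the variable $-1/R(z)^\flat$ therefore has the law of
\[
Z(z)=E+\eta\,\mathcal C+A_+(z)^{1/\beta}S_1-A_-(z)^{1/\beta}S_2 .
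\]
The density of $Z(z)$ is at most $CA^{-1/\beta}$. Hence $A=\E|Z(z)|^{-\beta}\le C/A$, and $A$ is bounded. So the variables $Z(z)$ are tight, which in turn gives $A\ge c$. Their densities are thus uniformly bounded, and $\log|R(z)^\flat|$ is tight. Since $\log|\cos\theta+\mathcal C\sin\theta|$ is tight uniformly in $\theta$, (a) follows.

In (b), the uniform bound $\Prob[|R(z)^\flat|>M]\le C/M$ shows that $A_\pm(z_l)\to A_\pm$. This gives (\ref{Z}) with $A_++A_->0$. If $A_->0$, then $Z$ is negative with positive probability, so $A_+>0$. The converse holds likewise. Thus both numbers are positive, and the density of $Z$ is positive everywhere.

Finally, for $t\ge0$ we have $\E e^{-it/R(z)}=\E e^{itZ(z)}$, and this has modulus at most $\exp(-ct^\beta)$. Hence $\E\im R(z_l)=\re\int_0^\infty\E e^{itZ(z_l)}dt$ converges to the stated integral, which is $\pi$ times the density of $Z$ at $0$.
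\end{proof}

\section{Lower bounds for the variance}\label{appB}

\begin{proof}[Proof of Lemma \ref{positive}]
\emph{The graph.} Let $E\neq0$ and let $v$ be large. The star on $v$ vertices has exactly one eigenvalue on the far side of $E$ from the origin. The path on $v$ vertices has none if $|E|\ge2$, and at least two otherwise. The expected number of components isomorphic to one of these two trees is at least $cn$. Condition on their vertex sets and on the rest of the graph. Each of them is then independently a star or a path, with fixed positive probabilities. Hence $\var N(E)\ge cn$.

\emph{L\'evy matrices.} Fix $z=E+i\eta$ and let $\varphi_n(h)=\E[N(z)\,|\,H_{12}=h]$. Projecting on functions of a single entry gives
\[
\var N(z)\ge\binom n2\var\varphi_n(H_{12}).
\]
Let $G^0$ be the resolvent with $H_{12}=H_{21}=0$. Then
\[
\varphi_n(h)-\varphi_n(0)=-\frac1\pi\E\arg\big((1+hG^0_{12})^2-h^2G^0_{11}G^0_{22}\big),
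\]
where the argument is continuous in $h$ and vanishes at $h=0$. By (\ref{ward}) and the convergence of the empirical distribution, $(G^0_{11},G^0_{22},G^0_{12})$ converges in distribution to $(R_1,R_2,0)$, with $R_1,R_2$ independent copies of $R(z)$. Thus $\varphi_n(h)-\varphi_n(0)\to-\kappa_z(h^2)$ locally uniformly, where
\[
\kappa_z(\xi)=\frac1\pi\E\arg(1-\xi R_1R_2).
\]
Since $H_{12}\to0$ in probability and $n\Prob[H_{12}^2\in\cdot\,]\to\Pi$ vaguely, we obtain
\[
\liminf_{n\to\infty}\frac1n\var N(z)\ge\frac12\int\kappa_z^2\,d\Pi .
\]

The function $\arg(1-\xi g_1g_2)$ is bounded and harmonic in each of $g_1,g_2\in\C_+$. Inserting its boundary values gives
\[
\kappa_z(\xi)=\Prob[\xi(R_1^\flat)_-(R_2^\flat)_->1]-\Prob[\xi(R_1^\flat)_+(R_2^\flat)_+>1].
\]
As $\eta\to0$ this converges to the same expression $\kappa_E(\xi)$ formed from $R(E)$, and
\[
\int\kappa_E\,d\Pi=A_-^2-A_+^2 .
\]
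By Fatou's lemma and Lemma \ref{approx}, it suffices to show that $A_+\ne A_-$.

Suppose that $A_+=A_-$. By (\ref{Z}), $Z-E$ is then symmetric and stable, so its density is strictly decreasing in the distance from the origin. For $E\ne0$ it follows that $A_-=\E[Z^{-\beta};Z>0]$ differs from $A_+=\E[|Z|^{-\beta};Z<0]$. This is a contradiction.
\end{proof}

\end{document}
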